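\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Cp}{\mathbb{C}_p}
\newcommand{\Fbar}{\overline{\mathbb{F}}_p}
\newcommand{\Kbar}{\overline{K}}
\newcommand{\Pone}{\mathbb{P}^1}
\newcommand{\OO}{\mathcal{O}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\pr}{pr}

\title{An open image theorem for iterates of maps with alternating monodromy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a polynomial of degree $d\geq5$ over a number field, with monodromy group $A_d$ and inseparable reduction at one prime. We prove that its arboreal Galois representation has finite index in the infinite wreath product of alternating groups at every base point that is neither periodic nor postcritical. The critical orbits may be infinite, and no conjecture or irreducibility hypothesis is assumed. For monodromy $S_d$ we prove that the odd part of the index is finite. The proof compares wild ramification along a backward orbit with $p$-adic equidistribution on finite covers.
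\end{abstract}
\maketitle

\section{Introduction}

Fix a number field $K$, a rational map $f\in K(x)$ of degree $d\geq2$, and a point $\alpha\in\Pone(K)$ that is not \emph{postcritical}, that is, not a critical value of any iterate $f^n$. Put $K_n=K(f^{-n}(\alpha))$ and $G_n=\Gal(K_n/K)$. The iterated preimages of $\alpha$ form a regular rooted tree, and the action on this tree embeds
\[G_K(f,\alpha):=\varprojlim_n G_n\]
in the iterated wreath product $[S_d]^\infty$. If $\Gal(f(x)-t/K(t))=A_d$, then the image lies in $[A_d]^\infty$. By analogy with Serre's open image theorem, one expects $G_K(f,\alpha)$ to have finite index in the group attached to a transcendental base point, unless $\alpha$ is dynamically special; see \cite{JonesSurvey} and \cite[Question 1.1]{BDGHT}.

For maps with an infinite critical orbit, the known results over number fields are of two kinds. The general theorems, in degrees $2$ and $3$, assume the \emph{abc}-conjecture or Vojta's conjecture \cite{GNT,BT}. They also assume \emph{eventual stability}, meaning that the number of Galois orbits on $f^{-n}(\alpha)$ is bounded. Jones and Levy \cite{JL} conjectured this for all non-periodic $\alpha$; it fails for some power maps \cite{TZ} and is otherwise open in general. The unconditional theorems require a base point chosen to suit the map. This is the case in the work of Odoni \cite{Odoni}, Stoll \cite{Stoll}, and Bush, Hindes and Looper \cite{BHL}, in the solutions of Odoni's conjecture \cite{Looper,Kadets,Specter,BJ}, and in the theorem of Han and Tucker \cite{HT} on $x^q+c$ at strictly preperiodic points. We know of no map with an infinite critical orbit for which finite index has been proved at all wandering, non-postcritical base points. Here we obtain such maps in every degree $d\geq5$.

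Say that $f$ has \emph{inseparable reduction} at a prime $\mathfrak p$ if it has good reduction there and the reduced map has derivative zero. For a monic polynomial with $\mathfrak p$-integral coefficients, this just means $f'\equiv0\pmod{\mathfrak p}$.

\begin{thm}\label{thm:open}
Let $f\in K[x]$ have degree $d\geq5$. Suppose that $\Gal(f(x)-t/K(t))=A_d$ and that $f$ has inseparable reduction at some prime of $K$. If $\alpha\in K$ is not postcritical, then
\[\Big[[A_d]^\infty:G_K(f,\alpha)\Big]<\infty\]
if and only if $\alpha$ is not periodic.
\end{thm}

The hypotheses on $f$ persist under finite extension of $K$, so $\alpha$ may be any algebraic number. We deduce Theorem~\ref{thm:open} from the following result, which also covers symmetric monodromy and rational maps.

\begin{thm}\label{thm:main}
Let $f\in K(x)$ have degree $d\geq5$, geometric monodromy group $A_d$ or $S_d$, and inseparable reduction at some prime of $K$. Let $\alpha\in\Pone(K)$ be non-postcritical, and assume one of the following:
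\begin{enumerate}
\item[\textup{(1)}] $f$ is a polynomial and $\alpha$ is not periodic;
\item[\textup{(2)}] $\alpha$ is not preperiodic, and some $t_0\in\Pone(\Kbar)$ that is not a critical value of $f$ has exactly one critical value among its preimages.
\end{enumerate}
Then
\[\Gal(K_{n+1}/K_n)\supseteq A_d^{\,d^n}\qquad\text{for all sufficiently large }n.\]
In particular, the odd part of $\big[[S_d]^n:G_n\big]$ is bounded. If $\Gal(f(x)-t/K(t))=A_d$, then $G_K(f,\alpha)$ has finite index in $[A_d]^\infty$.
\end{thm}

In each degree $d\geq5$, a positive proportion of the monic polynomials in $\mathbb Z[x]$ satisfy the hypotheses on $f$: fix a prime $p\mid d$, require $f'\equiv0\pmod p$, and recall that the generic monodromy group is $S_d$. K\"onig, Neftin and Rosenberg \cite{KNR} proved the analogous containment for polynomials at a transcendental base point, and at infinitely many rational base points for certain postcritically finite polynomials. They point out that in general it is not known to hold for infinitely many $\alpha$, even if one asks only for infinitely many $n$.

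\begin{cor}\label{cor:examples}\leavevmode
\begin{enumerate}
\item[\textup{(1)}] Let $f(x)=x^5-10x^3+45x$ and $K=\QQ(\sqrt5)$. Both finite critical points of $f$ have infinite orbit, and $G_K(f,\alpha)$ has finite index in $[A_5]^\infty$ for every nonzero $\alpha\in K$.
\item[\textup{(2)}] For each $d\geq5$ there are a map $f\in\QQ(x)$ of degree $d$ with an infinite critical orbit, and a field $K_0$ of degree at most $2$, with the following property. For every number field $K\supseteq K_0$ and every $\alpha\in\Pone(K)$ that is neither preperiodic nor postcritical, $G_K(f,\alpha)$ has finite index in $[A_d]^\infty$.
\end{enumerate}
\end{cor}

\begin{cor}\label{cor:density}
Under the hypotheses of Theorem~\ref{thm:main}, the pair $(f,\alpha)$ is eventually stable. Moreover, for any $a\in\Pone(K)$, the set of primes $\mathfrak q$ such that $f^n(a)\equiv\alpha\pmod{\mathfrak q}$ for some $n$ with $f^n(a)\neq\alpha$ has density zero.
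\end{cor}

We do not bound the $2$-part of the index when the monodromy group is $S_d$, and unicritical maps are not covered. Both questions concern abelian quotients, which are normally controlled by primitive prime divisors in the critical orbits. Our proof uses no such primes. It works at the single prime of inseparable reduction, a kind of prime used in \cite{JL,BHL} to obtain irreducibility.

The idea is as follows. If the Galois group is too small above infinitely many points of a backward orbit, then these points lift to a fixed cover without any extension of their fields of definition. By Yuan's equidistribution theorem, conjugates of the lifts approach every component of the special fibre of that cover. Group theory provides a component that is highly inseparable over the base, so the points are close to $p^j$-th powers with $j$ large. A local computation shows that this is impossible.

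Non-archimedean equidistribution has recently been applied to other Galois-theoretic questions in \cite{XY,JSX,FP}. Deep ramification along a backward orbit under inseparable reduction is studied by Barcau and Pa\c{s}ol \cite{BP}; we prove the form we need directly. The purely group-theoretic lemmas are collected in the appendix.

\section{Main arguments}

Until Theorem~\ref{thm:main} is proved, $f$ and $\alpha$ satisfy its hypotheses. The sets $V_n=f^{-n}(\alpha)$ are pairwise disjoint because $\alpha$ is not periodic; they are the levels of the tree. A \emph{backward orbit} is a sequence $(\beta_n)_{n\geq0}$ with $f(\beta_{n+1})=\beta_n$. A backward orbit in the tree consists of distinct points whose canonical heights tend to $0$.

For a regular rooted $d$-ary tree, let $B_k\cong A_d^{\,d^{k-1}}$ be the group of automorphisms of the first $k$ levels that fix level $k-1$ and permute the children of each of its vertices evenly. Adapting the terminology of \cite{KNR}, call a group acting on the tree \emph{large at level $k$} if its image on the first $k$ levels contains $B_k$. Let $M_k$ be the geometric monodromy group of $f^k$. By Lemma~\ref{lem:geometric}, $M_k$ is large at each of the levels $1,\dots,k$.

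We begin with the local theory. Let $\mathfrak p\mid p$ be a prime of inseparable reduction, and choose an embedding $\Kbar\subset\Cp$ above it. Normalize the valuation $v$ by $v(K_{\mathfrak p}^*)=\mathbb Z$, and let $F$ be the maximal unramified extension of $K_{\mathfrak p}$. Write
\[v(z,z')=v(z-z')-\min(0,v(z))-\min(0,v(z'))\]
for the chordal valuation on $\Pone(\Cp)$, extended to $\infty$ as usual. Set
\[\rho(z)=\min\big(1,v(z,a)\big)\in(0,1],\]
where $a\in\Pone(F)$ has the same reduction as $z$. This does not depend on $a$.

In coordinates centred at $a$ and $f(a)$, the map $f$ is given on the residue disc of $z$ by a series $\sum_{i\geq1}c_iT^i$ over $\OO_F$ with $v(ic_i)\geq1$ for all $i$. The index $N$ of its first unit coefficient is divisible by $p$, and $f$ is $N$-to-one on the disc. It follows that
\begin{equation}\label{eq:rho}
\rho(f(z))=\min\big(1,N\rho(z)\big),
\end{equation}
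and Taylor expansion gives
\begin{equation}\label{eq:contract}
v(f(z),f(z'))\geq v(z,z')+1\qquad\text{whenever }v(z,z')\geq1.
\end{equation}

\begin{lem}\label{lem:local}
Let $(\beta_n)$ be a backward orbit in $\Pone(\overline F)$ with $\rho(\beta_m)<1$, and put $\nu=\rho(\beta_m)\,[F(\beta_m):F]$. Let $F'/F$ be finite, let $Q$ be a power of $p$, and let $\epsilon>0$. Suppose that for infinitely many $n$ there is $z_n\in F'(\beta_n)$ with $v(\beta_n-z_n^Q)\geq\epsilon$. Then $Q\leq\nu$.
\end{lem}

The point is that $\nu$ does not depend on $F'$ or $\epsilon$.

\begin{proof}
For $n\geq m$ put $F_n=F(\beta_n)$ and $\rho_n=\rho(\beta_n)$, and let $N_n\geq2$ be the degree of $f$ on the residue disc of $\beta_{n+1}$. Then $\rho_{n+1}=\rho_n/N_n$ by \eqref{eq:rho}. Also $[F_{n+1}:F_n]\leq N_n$, because the conjugates of $\beta_{n+1}$ over $F_n$ all lie in its residue disc. So the positive integers $\rho_n[F_n:F]$ are non-increasing. Increasing $m$, which can only lower $\nu$, we may assume that they all equal $\nu$. The conjugates $\sigma\beta_n$ of $\beta_n$ over $F_m$ are then exactly the solutions of $f^{n-m}(z)=\beta_m$ in the residue disc of $\beta_n$.

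We first show that the valuation $\delta_n$ of the different of $F_n/F_m$ tends to infinity. Choose $z$ with $v(z,\sigma\beta_n)=\min(1,v(\beta_n,\sigma\beta_n))$ for all $\sigma$; in particular $v(z,\beta_n)=1$. Weierstrass preparation and \eqref{eq:contract} give
\begin{equation}\label{eq:sum}
\sum_\sigma\min\big(1,v(\beta_n,\sigma\beta_n)\big)=v(f^{n-m}(z),\beta_m)\geq n-m+1.
\end{equation}
Let $\varpi$ be a uniformizer of $F_n$, and write the local coordinate of $\beta_n$ as $R(\varpi)$ with $R\in\OO_F[T]$. This element has valuation $\nu\,v(\varpi)<1$, so the reduction of $R$ vanishes to order exactly $\nu$ at $0$. Hence $R(T)-R(\varpi)$ has $\nu$ roots $\varpi_1,\dots,\varpi_\nu$ in the open unit disc, and
\[v(\beta_n,\sigma\beta_n)=\sum_{i=1}^\nu v(\sigma\varpi-\varpi_i).\]
If $\tau\varpi$ is a conjugate nearest to $\varpi_i$, then $v(\sigma\varpi-\varpi_i)\leq v(\sigma\varpi-\tau\varpi)$ for all $\sigma$. Therefore $\sum_\sigma\min(1,v(\sigma\varpi-\varpi_i))\leq1+\delta_n$. With \eqref{eq:sum}, this gives $n-m+1\leq\nu(1+\delta_n)$.

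We now use a theorem of Coates and Greenberg \cite[\S2]{CG}: if a field is an increasing union of finite extensions of $\QQ_p$ whose differents have unbounded valuation, then the trace from any finite extension of it maps the maximal ideal onto the maximal ideal. This applies to $F_\infty=\bigcup F_n$, whose value group is dense. Assume, as we may, that $\epsilon\leq1$, and fix an integral $\gamma\in F'F_\infty$ whose trace to $F_\infty$ satisfies $v(\Tr\gamma)<\epsilon/2Q$.

Take one of the given $n$, so large that $\gamma\in F'F_n$, that $[F'F_n:F_n]=[F'F_\infty:F_\infty]$, and that $\rho_n<\epsilon/2$. Replacing $\beta_n$ and $z_n$ by their reciprocals if necessary, we may assume that both are integral. Each conjugate $\tau z_n$ over $F_n$ satisfies $(\tau z_n-z_n)^Q\equiv\tau z_n^Q-z_n^Q\pmod p$, so $v(\tau z_n-z_n)\geq\epsilon/Q$. Thus
\[z'=\Tr(\gamma z_n)/\Tr(\gamma)\in F_n\qquad\text{satisfies}\qquad v(z'-z_n)>\epsilon/2Q.\]
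Choose $a\in\OO_F$ with the same reduction as $z_n$. Then $\beta_n-a^Q$ has valuation $\rho_n$, and it differs from $(z_n-a)^Q$ by an element of valuation at least $\epsilon$. So $v(z_n-a)=\rho_n/Q$, and hence $v(z'-a)=\rho_n/Q$. Since $z'-a\in F_n$, the number $\nu/Q=[F_n:F]\,\rho_n/Q$ is an integer.
\end{proof}

The global input is the next lemma. The \emph{Gauss valuation} on $\Cp(t_1,\dots,t_r)$ assigns to a polynomial the least valuation of its coefficients.

\begin{lem}\label{lem:equi}
Let $L/K$ be finite, let $Y/L$ be a normal, geometrically irreducible projective variety, and let $\psi:Y\to(\Pone)^r$ be finite and surjective. Let $(y_n)$ be a Zariski dense sequence in $Y(\Kbar)$ such that the canonical heights of the coordinates of $\psi(y_n)$ tend to $0$. Let $\xi$ be any extension of the Gauss valuation to $\Cp(Y)$, let $\phi_1,\dots,\phi_s\in\Cp(Y)^*$, and let $\epsilon>0$. Then there is $\sigma\in\Gal(\Kbar/L)$ such that, for infinitely many $n$, every $\phi_i$ is regular at $\sigma y_n$ and
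\[|v(\phi_i(\sigma y_n))-\xi(\phi_i)|<\epsilon.\]
\end{lem}

\begin{proof}
Give $\OO(1,\dots,1)$ the canonical adelic metric of $f\times\dots\times f$ and pull it back by $\psi$. The result is ample and semipositive, and $Y$ has height $0$ by the projection formula. Pass to a generic subsequence, that is, one with only finitely many terms in each proper closed subset. Yuan's theorem \cite[Theorem 3.1]{Yuan} states that the Galois orbits of a generic sequence whose heights tend to the height of $Y$ equidistribute, on the Berkovich space of $Y$ over $\Cp$, with respect to the normalized Chambert-Loir measure.

Since $f$ has good reduction, the metric at our place comes from an ample bundle on the normalization in $Y$ of the standard model of $(\Pone)^r$. The measure therefore gives positive mass to the point attached to each component of the special fibre \cite{CL}. These points are the extensions of the Gauss valuation.

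The required conditions define an open neighbourhood $U$ of $\xi$. So the Haar measure of $\{\sigma:\sigma y_n\in U\}$ is bounded away from $0$ for large $n$. By Fatou's lemma, some $\sigma$ lies in infinitely many of these sets.
\end{proof}

Let $E_k$ be the splitting field of $f^k(x)-t$ over $\Cp(t)$; its Galois group is $M_k$. Let $\xi$ extend the Gauss valuation to $E_k$, and let $P\leq M_k$ be its inertia group. The Gauss valuation on $\Cp(t)$ has divisible value group, and its finite extensions have no defect by the stability theorem of Grauert and Remmert; see \cite{Kuhlmann}. Hence $P$ is a $p$-group, and for each $J\leq M_k$ the residue field of $E_k^J$ has inseparable degree $[P:P\cap J]$ over $\Fbar(\bar t)$. We record two consequences.
\begin{enumerate}
\item[(a)] The element $\bar t$ is a $[P:P\cap J]$-th power in the residue field of $E_k^J$. Indeed, if a function field $\kappa$ of one variable over $\Fbar$ has inseparable degree $Q$ over $\Fbar(\bar t)$, then its maximal separable subextension is $\kappa^Q$.
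\item[(b)] Every $P$-orbit on level $i\leq k$ has at least $2^i$ elements. Indeed, if $f^i(x)=t$, then $\bar f^{\,i}(\bar x)=\bar t$ by good reduction. So $\Cp(x)$ has residue field $\Fbar(\bar x)$, whose inseparable degree is that of $\bar f^{\,i}$.
\end{enumerate}

We can now check that Lemma~\ref{lem:local} applies to some conjugate of every backward orbit.

\begin{lem}\label{lem:escape}
If $(\beta_n)$ is a backward orbit in the tree, then $\rho(\sigma\beta_m)<1$ for some $m$ and some $\sigma\in\Gal(\Kbar/K)$.
\end{lem}

\begin{proof}
Suppose that $\rho=1$ at all conjugates of all $\beta_n$. Let $c$ be the largest value of $\xi(x_1-y_1)$, where $x_1\neq y_1$ are roots of $f(x)=t$ and $\xi$ runs over the finitely many extensions of the Gauss valuation to $E_1$. Fix $k>c+1$, and let $Y$ be the smooth projective model over $K$ of the curve
\[f^k(x)=f^k(y),\qquad f^{k-1}(x)\neq f^{k-1}(y),\]
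mapped to $\Pone$ by $t=f^k(x)$. Being large at all levels, $M_k$ is transitive on such pairs $(x,y)$. So $Y$ is geometrically irreducible, and $\Cp(Y)=\Cp(x,y)\subseteq E_k$ for any such pair.

By (b) we may take $y=sx$ with $s\in P$. Put $x_1=f^{k-1}(x)$ and $y_1=f^{k-1}(y)$. The functions $x,y,x_1,y_1$ have transcendental residues, hence valuation $0$. Moreover $\xi(x-y)>0$ and $\xi(x_1-y_1)\leq c$.

By Northcott's theorem the degrees of the $\beta_n$ are unbounded. So for infinitely many $n$ there is $\tau_n\in\Gal(\Kbar/K)$ fixing $\beta_n$ and moving $\beta_{n+1}$. The pairs $(\beta_{n+k},\tau_n\beta_{n+k})$ give infinitely many points of $Y$, lying over the $\beta_n$. By Lemma~\ref{lem:equi}, some conjugate $(z,z')$ of one of them satisfies
\[v(z,z')>0\qquad\text{and}\qquad v(f^{k-1}(z),f^{k-1}(z'))<c+1.\]
Since $\rho(z)=\rho(z')=1$, the first inequality forces $v(z,z')\geq1$. Then \eqref{eq:contract} gives $v(f^{k-1}(z),f^{k-1}(z'))\geq k$, a contradiction.
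\end{proof}

The following proposition is the main step. Its first part concerns one backward orbit, and its second part will separate different ones.

\begin{prop}\label{prop:key}
Let $(\beta_n)$ be a backward orbit in the tree. There is $k\geq2$ with the following properties.
\begin{enumerate}
\item[\textup{(i)}] For all large $n$, the group $\Gal(\Kbar/K(\beta_n))$ is large at level $k$ of the tree above $\beta_n$.
\item[\textup{(ii)}] Let $L/K$ be finite, and let $(\beta'_n)$ be a backward orbit in the tree such that
\[L(\beta_n)=L(\beta'_n)\quad\text{and}\quad L(f^{-k}(\beta_n))=L(f^{-k}(\beta'_n))\quad\text{for all }n.\]
Then the points $(\beta_n,\beta'_n)$ are not Zariski dense in $\Pone\times\Pone$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma~\ref{lem:escape}, we can choose the embedding $\Kbar\subset\Cp$ so that $\rho(\beta_m)<1$ for some $m$. Let $\nu$ be as in Lemma~\ref{lem:local}. Choose $k\geq2$ so that $2^{k-1}$ is at least the constant $Q_0(d,\nu)$ of Lemma~\ref{lem:count}. Write $M=M_k$, and let $X\to\Pone$ be the Galois closure of $f^k$ over $\Kbar$.

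We treat both parts at once. In (i) put $r=1$, $w_n=\beta_n$ and $L=K$. In (ii) put $r=2$ and $w_n=(\beta_n,\beta'_n)$. Enlarging $L$ is harmless, so assume that $\beta_m$, the cover $X$ and the action of $M$ are all defined over $L$.

The cover $X^r\to(\Pone)^r$ has group $M^r$ and is unramified over $w_n$. Choose a point above $w_n$. It identifies the Galois group over $L(\beta_n)$ of the trees of height $k$ above the coordinates of $w_n$ with a subgroup $H_n\leq M^r$. The image $y_n$ of the chosen point in $X^r/H_n$ is rational over $L(\beta_n)$.

Suppose that the assertion fails. As $M^r$ has finitely many subgroups, there is then a subgroup $H$ such that the $w_n$ with $H_n=H$ are Zariski dense, and
\begin{itemize}
\item in (i), $H$ does not contain $B_k$;
\item in (ii), both projections $H\to M$ are injective.
\end{itemize}
The corresponding points $y_n$ are Zariski dense in $Y=X^r/H$.

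Let $\xi$ be any extension of the Gauss valuation to $\Cp(X^r)$, with inertia group $I\leq M^r$. Let $t$ be the first coordinate on $(\Pone)^r$, and let $P$ be the inertia group of the restriction of $\xi$ to the first copy of $E_k$. Then $\pr_1(I)\leq P$. We claim that
\begin{equation}\label{eq:index}
Q:=[P:\pr_1(H\cap I)]\leq\nu.
\end{equation}
The fixed field of $H\cap I$ contains $E_k^{\pr_1(H\cap I)}$, so by (a) the element $\bar t$ is a $Q$-th power in its residue field. That residue field is separable over the residue field of $\Cp(Y)$, because $H\cap I$ is the inertia group of $\Cp(X^r)/\Cp(Y)$. Hence there is $\phi\in\Cp(Y)$ with $\xi(t-\phi^Q)>0$. Perturbing its coefficients, we may assume that $\phi$ is defined over a number field $L'\supseteq L$ and that $\phi^Q\neq t$.

Apply Lemma~\ref{lem:equi} to $\phi$ and $t-\phi^Q$. It gives $\sigma\in\Gal(\Kbar/L)$ and $\epsilon>0$ such that, for infinitely many $n$,
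\[v\big(\sigma\beta_n-\phi(\sigma y_n)^Q\big)\geq\epsilon\qquad\text{with}\qquad\phi(\sigma y_n)\in L'(\sigma\beta_n).\]
The backward orbit $(\sigma\beta_n)$ passes through $\beta_m$. So Lemma~\ref{lem:local}, with $F'=FL'$, proves \eqref{eq:index}.

Now fix one $\xi$. In (i) put $H^\sharp=H$. In (ii), let $P'$ be the inertia group on the second copy of $E_k$, so that $I\leq P\times P'$, and put $H^\sharp=\pr_1(H\cap(M\times P'))$. This is a $p$-group, since $\pr_2$ is injective on $H$. In neither case does $H^\sharp$ contain $B_k$.

Apply \eqref{eq:index} to the conjugates of $\xi$ under $B_k$, acting on the first factor. We obtain
\[[P:P\cap bH^\sharp b^{-1}]\leq\nu\qquad\text{for all }b\in B_k.\]
By (b), the $P$-orbits on level $k-1$ have at least $Q_0(d,\nu)$ elements. Lemma~\ref{lem:count} now gives $B_k\leq H^\sharp$, a contradiction.
\end{proof}

\begin{proof}[(Proof of Theorem~\ref{thm:main})]
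We first treat the subtrees separately, and then show that they are independent.

\medskip
\noindent\textbf{Step 1: single subtrees.}
Call a vertex $\beta$ \emph{good} if $\Gal(\Kbar/K(\beta))$ is large at levels $1$ and $2$ of the tree above $\beta$. Largeness at level $k$ above $\beta_n$ implies largeness at level $1$ above $\beta_{n+k-1}$ and at level $2$ above $\beta_{n+k-2}$. So by Proposition~\ref{prop:key}(i), each backward orbit has an index $n_0$ such that $\beta_n$ is good for all $n\geq n_0$. Every descendant of $\beta_{n_0}$ is then conjugate to some such $\beta_n$, and is good as well. By K\"onig's lemma there is $m_0$ such that all vertices of level at least $m_0$ are good. Lemma~\ref{lem:localglobal} shows that, for $\beta\in V_{m_0}$, the group $\Gal(\Kbar/K(\beta))$ is large at every level above $\beta$.

Put $L=K_{m_0}$ and $\Gamma=\Gal(\Kbar/L)$. On the first $k$ levels above $\beta\in V_{m_0}$, the group $B_k$ is a minimal normal subgroup of the image of $\Gal(\Kbar/K(\beta))$. The image of $\Gamma$ is normal of index at most $[L:K]$, so it contains $B_k$ once $|B_k|>[L:K]$. Thus there is $m_1>m_0$ such that $\Gamma$ is large at every level $k\geq m_1-m_0$ above every $\beta\in V_{m_0}$.

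\medskip
\noindent\textbf{Step 2: linked vertices.}
Call two distinct vertices $u,u'$ of levels at least $m_1$ \emph{linked} if $L(u)=L(u')$. We claim that there is $m_2\geq m_1$ such that no two vertices of levels at least $m_2$ are linked.

Suppose that $u,u'$ are linked and that both levels exceed $m_1$. By Lemma~\ref{lem:blocks}, the stabilizer $\Gamma_{f(u)}$ is the smallest subgroup of $\Gamma$ properly containing $\Gamma_u$, and likewise for $u'$. So $L(f(u))=L(f(u'))$. Also $f(u)\neq f(u')$, because siblings have different stabilizers. Hence $f(u)$ and $f(u')$ are linked. By Northcott's theorem, only finitely many linked pairs have a member of level $m_1$.

If the claim fails, K\"onig's lemma therefore gives backward orbits $(\beta_n)$ and $(\beta'_n)$ that are linked for every $n$. By Step 1, $L(f^{-k}(\beta_n))$ is the Galois closure of $L(\beta_{n+k})$ over $L(\beta_n)$, and likewise for $\beta'_n$. So Proposition~\ref{prop:key}(ii) shows that the points $w_n=(\beta_n,\beta'_n)$ are not Zariski dense.

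Let $\mathcal C$ be the union of the one-dimensional components of their closure, and put $\Phi=f\times f$. Each component contains infinitely many $w_n$, and $\Phi(w_{n+1})=w_n$. So $\Phi$ permutes the components, and some iterate $\Phi^N$ preserves each of them. The curve $\mathcal C$ contains $w_n$ for large $n$, hence for all $n$.

By symmetry assume that $\beta_0\in V_a$ and $\beta'_0\in V_{a-j}$ with $j\geq0$. Then $\Phi^a(w_0)=(\alpha,f^j(\alpha))$ lies on both $\mathcal C$ and the graph $\Delta$ of $f^j$. No $w_n$ lies on $\Delta$: for $j=0$ this holds because $\beta_n\neq\beta'_n$, and for $j>0$ because $[L(\beta_n):L(f^j(\beta_n))]=d^j$. So $\Delta$ is not a component of $\mathcal C$, and $\mathcal C\cap\Delta$ is a finite set stable under $\Phi$. It follows that $\alpha$ is preperiodic. This proves the claim under hypothesis (2).

Now assume (1). The monodromy group of $f^N$ is not solvable, so $f^N$ is not conjugate to a power map or, up to sign, to a Chebyshev polynomial. For such a polynomial we use two classical results. By Medvedev and Scanlon \cite[Theorem 6.24]{MS}, an irreducible $\Phi^N$-invariant curve that is neither horizontal nor vertical has the form $y=h(x)$ or $x=h(y)$, where $h$ is a polynomial commuting with $f^N$. By Ritt \cite{Ritt}, if $\deg h\geq2$ then $h$ and $f$ have a common iterate. No component of $\mathcal C$ is horizontal or vertical, since neither backward orbit repeats a point.

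Suppose that some component has $\deg h\geq2$; the two forms are symmetric here, so say it is $y=h(x)$. Then $\Kbar(f^i(x))\subseteq\Kbar(h(x))\subsetneq\Kbar(x)$ for some $i$. Lemma~\ref{lem:blocks}, applied to $M_i$, gives $h=h_1\circ f$. If $L'\supseteq L$ is a number field of definition of $h_1$, then
\[L'(\beta_n)=L'(\beta'_n)\subseteq L'(\beta_{n-1})\]
for infinitely many $n$. But $[L'(\beta_n):L(\beta_n)]$ is eventually constant, so $[L'(\beta_n):L'(\beta_{n-1})]=d$ for large $n$. This is a contradiction.

Every component of $\mathcal C$ is therefore the graph of a linear polynomial commuting with $f^N$. In particular, if one coordinate of a point of $\mathcal C$ is periodic, so is the other. If $j>0$, let $\ell\geq1$ be least such that $f^\ell(\alpha)$ is periodic; then $(f^{\ell-1}(\alpha),f^{\ell-1+j}(\alpha))\in\mathcal C$ violates this property. If $j=0$, then $\alpha\neq\infty$ is fixed by a linear polynomial $h\neq x$ commuting with $f^N$. As $h$ has only one finite fixed point, $f^N(\alpha)=\alpha$, contrary to (1). This proves the claim.

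\medskip
\noindent\textbf{Step 3: counting composition factors.}
For a $\Gamma$-orbit $O$ of vertices of level at least $m_2$, let $C_O$ be the kernel of the action of $\Gamma$ on $f^{-1}(O)$. By Step 1, $\Gamma/C_O$ contains $A_d^{\,O}$. This is a minimal normal subgroup with trivial centralizer, so it is the only minimal normal subgroup. The normalizers in $\Gamma$ of its simple factors are the groups $\Gamma_u$ with $u\in O$. An equality $C_O=C_{O'}$ with $O\neq O'$ would therefore produce linked vertices, contrary to Step 2.

Thus the $A_d^{\,O}$ are chief factors of $\Gamma$ with pairwise distinct centralizers, and so they are pairwise non-isomorphic as $\Gamma$-groups. By the Jordan--H\"older theorem, those coming from levels $m_2,\dots,n$ all occur, as different factors, in a chief series of $\Gal(K_{n+1}/L)$. Let $s_i$ be the number of composition factors of $\Gal(K_{i+1}/K_i)$ isomorphic to $A_d$. We have shown that
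\[\sum_{i=0}^n s_i\geq\sum_{i=m_2}^n d^i.\]
On the other hand, $\Gal(K_{i+1}/K_i)\leq S_d^{\,d^i}$, and filtering by coordinates gives $s_i\leq d^i$. Hence $s_i=d^i$ for all but finitely many $i$. For these $i$, the intersection of $\Gal(K_{i+1}/K_i)$ with $A_d^{\,d^i}$, being normal of $2$-power index, has $d^i$ composition factors $A_d$. It is therefore all of $A_d^{\,d^i}$. The assertions about indices follow by comparing orders level by level.
\end{proof}

\begin{proof}[(Proof of Theorem~\ref{thm:open})]
The geometric monodromy group is a nontrivial normal subgroup of $A_d$, so it equals $A_d$. If $\alpha$ is not periodic, Theorem~\ref{thm:main} applies. If $\alpha$ is periodic, then $G_K(f,\alpha)$ fixes the infinite path that runs backwards around its cycle, and so has infinite index.
\end{proof}

\begin{proof}[(Proof of Corollary~\ref{cor:examples})]
For (1), we have $f'=5(x^2-3)^2$ and $f\equiv x^5\pmod 5$. The critical values are $\pm24\sqrt3$, and $f(x)-t$ has discriminant $5^5(t^2-1728)^2$. Its Galois group over $K(t)$ is transitive, lies in $A_5$ and contains a $3$-cycle, so it is $A_5$. Since $f(x)/x=(x^2-5)^2+20$, every nonzero real number has infinite orbit. The finite critical orbits lie in $\sqrt3\,\mathbb Z\setminus\{0\}$, which does not meet $K$. Now apply Theorem~\ref{thm:open}.

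For (2), let $f=g+c$, where $c$ is a large positive integer and
\[g(x)=x^d-\frac{2d}{d-1}x^{d-1}+\frac{d}{d-2}x^{d-2}\quad(d\text{ odd}),\qquad
g(x)=x^{d-1}\,\frac{(d-2)x-d}{(d-2)-dx}\quad(d\text{ even}).\]
The critical points are $0,1,\infty$, and they have distinct images. The local degrees are $d-2,3,d$ in the first case and $d-1,3,d-1$ in the second. The geometric monodromy group is generated by even permutations. It is primitive, because it is transitive and contains a cycle whose length exceeds $d/2$ and is prime to $d$. It also contains a $3$-cycle, so it is $A_d$. The arithmetic monodromy group is then $A_d$ over a field $K_0$ of degree at most $2$.

The map $g$ reduces to $x^d$ at every odd prime dividing $d$, and at $2$ if $4\mid d$. At least one such prime exists, so $f$ has inseparable reduction. For large $c$, the orbit of $0$ tends to infinity. For even $d$ and large $c$, the point $t_0=f(c)$ differs from $c$, $c+1$, $\infty$ and $f(c+1)$, so it is as required in Theorem~\ref{thm:main}(2). The result follows from that theorem.
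\end{proof}

\begin{rmk}
Theorem~\ref{thm:open} applies to families of large dimension. Let $d\geq5$ be a power of an odd prime $p$, and let $f'=d\,h^2$ with $h\in\mathbb Z[x]$ monic and $f(0)\in\mathbb Z$. Then $f\equiv x^d+f(0)\pmod p$. If $f$ has $(d-1)/2$ distinct finite critical values, its geometric monodromy group is transitive and generated by $3$-cycles, hence is $A_d$. So the theorem applies over an extension of $\QQ$ of degree at most $2$.
\end{rmk}

\begin{proof}[(Proof of Corollary~\ref{cor:density})]
For large $n$, the children of any vertex of $V_n$ are conjugate, so the number of Galois orbits on $V_n$ is eventually constant.

For the density statement we follow the martingale argument of Jones \cite{JonesDensity}; compare \cite{KNR}. Let $Z_n$ be the number of points of $V_n$ fixed by a Haar-random element of $G_K(f,\alpha)$. Fix $n$. For all but finitely many of the primes in question, $\alpha$ has an $n$-th preimage in the residue field, and so Frobenius fixes a point of $V_n$. By the Chebotarev theorem, their upper density is at most the probability that $Z_n>0$.

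For large $n$, condition on the action on $V_n$ and on the signs of the permutations induced on the children of the fixed vertices. By Theorem~\ref{thm:main}, these permutations are then independent and uniform in cosets of $A_d$. Each coset has one fixed point on average, so $(Z_n)$ is eventually a martingale, and it is almost surely eventually constant. Each coset also contains a derangement, so from a value $z>0$ the process drops to $0$ with conditional probability at least $|A_d|^{-z}$. Hence $Z_n\to0$ almost surely.
\end{proof}

\section{Appendix: Large Groups of Tree Automorphisms}

Throughout, $d\geq5$. For a group $H$ acting on the regular rooted $d$-ary tree, $H^{[k]}$ denotes its image on the first $k$ levels, $H_x$ the stabilizer of a vertex $x$, and $x^-$ the parent of $x$. We use Scott's lemma \cite{Scott}: if a proper subgroup of a finite power of $A_d$ projects onto every factor, then two of its projections have the same kernel. Lemmas~\ref{lem:blocks}--\ref{lem:geometric} are close to arguments in \cite{KNR}, and the polynomial case of Lemma~\ref{lem:geometric} is due to its authors. We include proofs for completeness.

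\begin{lem}\label{lem:blocks}
Let $H$ be large at level $k$, and let $x$ have level $k$. Then $H_{x^-}$ is the smallest subgroup of $H$ properly containing $H_x$.
\end{lem}

\begin{proof}
Clearly $H_x\subsetneq H_{x^-}$. A subgroup $J\supsetneq H_x$ contains $H_y$ for some $y\neq x$ in $Jx$. The even permutations of the children of $x^-$ that fix $x$ or $y$ lift to $J$, and they generate a group transitive on these children. Hence $J\supseteq H_{x^-}$.
\end{proof}

\begin{lem}\label{lem:dichotomy}
Let $k\geq2$, and let $H$ be large at levels $1,\dots,k-1$. Suppose that, for each $x$ of level $k-1$, the group $H_x$ induces at least $A_d$ on the children of $x$. Let $N=\ker(H^{[k]}\to H^{[k-1]})$. Then $N'=[N,N]\leq B_k$ projects onto every factor. Either $N'=B_k$, or the projections of $N'$ at two siblings of level $k-1$ have the same kernel.
\end{lem}

\begin{proof}
The projection of $N$ at $x$ is normalized by $A_d$, so it contains $A_d$ or is trivial. Suppose it is trivial. Then the stabilizer $J$ of $x$ in $H^{[k-1]}$ has a homomorphism $\lambda$ to $S_d$ whose image contains $A_d$. Let $J_i\leq J$ be the subgroup acting trivially on level $i$, and choose $i$ with $\lambda(J_i)\neq1$ and $\lambda(J_{i+1})=1$. By normality, $\lambda(J_i)\supseteq A_d$.

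Let $w$ be the vertex of level $i+1$ on the path from the root to $x$. By largeness at the later levels, $J/J_{i+1}$ is the full stabilizer of $w$ in $H^{[i+1]}$. It therefore has the normal subgroup
\[R=A_{d-1}\times\prod_{y\neq w^-}A_d,\]
where $y$ runs over level $i$. This subgroup contains the commutator subgroup of $J_i/J_{i+1}$ and has no subgroup of index $2$, so $\lambda(R)=A_d$. The images of its factors are commuting normal subgroups of $A_d$, so exactly one is nontrivial. By comparing orders, it is a factor indexed by some $y\neq w^-$. Uniqueness shows that $J$ fixes $y$. However, $B_i$ contains a $3$-cycle fixing $w^-$ and moving $y$, and by largeness it lifts to $J$. This contradiction shows that $N'$ projects onto every factor.

If $N'\neq B_k$, Scott's lemma gives two vertices $x\neq y$ whose projections have the same kernel. Having the same kernel is an $H$-invariant equivalence relation. If $x$ and $y$ are not siblings, a $3$-cycle in $B_{k-1}$ moving $x$ fixes $y$, and so $x$ is equivalent to one of its siblings.
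\end{proof}

\begin{lem}\label{lem:localglobal}
Suppose that, for every vertex $x$, the group $H_x$ is large at levels $1$ and $2$ of the tree above $x$. Then $H$ is large at every level.
\end{lem}

\begin{proof}
Use induction and Lemma~\ref{lem:dichotomy}. Let $x$ have level $k-2$. The image of $N'$ on the two levels above $x$ lies in $B_2$, projects onto each factor, and is normalized by $B_2$. So it equals $B_2$, and the projections of $N'$ at the children of $x$ have different kernels.
\end{proof}

\begin{lem}\label{lem:geometric}
For $f$ as in Theorem~\ref{thm:main}, the group $\varprojlim M_k$ is large at every level.
\end{lem}

\begin{proof}
The stabilizer of a vertex acts on the tree above it as the whole group acts on the whole tree. By Lemma~\ref{lem:localglobal}, it suffices to treat level $2$. If $M_2$ is not large there, Lemma~\ref{lem:dichotomy} and the primitivity of $M_1$ show that all $d$ projections $N'\to A_d$ have the same kernel. They are then isomorphisms.

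Under hypothesis (2), an inertia generator over $t_0$ is a nontrivial element of $N$ supported on the children of one vertex. Its commutators with $N'$ give a nontrivial element of $N'$ supported there, a contradiction.

Under hypothesis (1), an inertia generator $\gamma$ at infinity is a $d^2$-cycle. So $\gamma^d\in N$ is a $d$-cycle in each coordinate. Conjugation by $\gamma$ gives an automorphism $\theta$ of $N'\cong A_d$ such that $\theta^d$ is conjugation by a $d$-cycle $c$. If $d\neq6$, then $\theta\in S_d$ commutes with $c$, so $\theta\in\langle c\rangle$ and $c=\theta^d=1$. If $d=6$, then $\theta^2\in\langle c\rangle$ in the same way, so $c=\theta^6$ has order at most $2$. Both conclusions are false.
\end{proof}

The last lemma converts the bound \eqref{eq:index} into largeness.

\begin{lem}\label{lem:count}
For each $\nu\geq1$ there is $Q_0=Q_0(d,\nu)$ with the following property. Let $H$ and $P$ be groups of automorphisms of the first $k$ levels. Suppose that every $P$-orbit on level $k-1$ has at least $Q_0$ elements, and that $[P:P\cap bHb^{-1}]\leq\nu$ for all $b\in B_k$. Then $B_k\leq H$.
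\end{lem}

\begin{proof}
Write $B=B_k$, and index its factors by the vertices of level $k-1$. Suppose that $A=H\cap B$ is a proper subgroup of $B$. We define a nonempty $H$-invariant set $O$ of these vertices and, for each $x\in O$, a condition $\mathcal E_x$ satisfied by all $c\in A$.

\medskip
\noindent\textbf{Case 1:} Some projection of $A$ is not onto. Let $O$ be the set of $x$ at which this happens. Let $\mathcal E_x$ say that $c_x$ lies in the image of $A$, and put $x'=x$.

\medskip
\noindent\textbf{Case 2:} All projections of $A$ are onto. Let $O$ be the set of $x$ whose projection has the same kernel as that of another vertex; it is nonempty by Scott's lemma. Choose a permutation $x\mapsto x'$ of $O$, without fixed points, such that $x$ and $x'$ have the same kernel. There is then an isomorphism $\phi_x$ with $c_{x'}=\phi_x(c_x)$ for all $c\in A$. Let $\mathcal E_x$ be this equation.

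\medskip
The group $P_0=P\cap HB$ preserves $O$ and contains every $P\cap bHb^{-1}$. Let $C\subseteq O$ be a $P_0$-orbit, so that $|C|\geq Q_0/\nu$. Choose $s\in P_0$ and $b\in B$ uniformly and independently. By hypothesis, $b^{-1}sb\in H$ with probability at least $1/\nu$. On average $s$ fixes one point of $C$, so it fixes more than half of $C$ with probability at most $2/|C|$.

Fix $s$ moving at least half of $C$, and suppose that some $B$-conjugate $h$ of $s$ lies in $H$. Then $b^{-1}sb$ has the same distribution as $b^{-1}hb$. The latter lies in $H$ only if $c=h^{-1}b^{-1}hb$ lies in $A$. The coordinates of $c$ are
\[c_x=\theta_x(b_{hx})^{-1}b_x\]
for certain isomorphisms $\theta_x$. So the event that $c$ satisfies $\mathcal E_x$ depends only on $b_x$, $b_{hx}$, $b_{x'}$ and $b_{hx'}$.

If $hx\neq x$, this event can fail. Indeed, let $b$ be supported at $x$, with $b_x=g$. Then $c_x=g$ is arbitrary, which settles Case 1. In Case 2, $c_{x'}$ is either $1$ or $\theta_{x'}(g)^{-1}$, and neither expression is an isomorphism in $g$, since $A_d$ is not abelian. The event therefore has probability at most $1-|A_d|^{-4}$.

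Each coordinate of $b$ occurs in at most four of the events, so each event shares a coordinate with at most twelve others. Among the moved vertices of $C$ we can thus choose at least $|C|/26$ whose events are independent. Altogether,
\[\frac1\nu\leq\frac2{|C|}+\big(1-|A_d|^{-4}\big)^{|C|/26},\]
which is false once $Q_0$ is large in terms of $d$ and $\nu$.
\end{proof}

\end{document}
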